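\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,fullpage}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ai}{\mathsf{Ai}}
\newcommand{\dist}{\mathrm d_\Omega}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\title[The diffracted front behind a smooth convex obstacle]{Asymptotics of the diffracted wave front behind a smooth convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
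The fundamental solution of the wave equation outside a smooth strictly convex obstacle in $\R^d$, with Dirichlet or Neumann conditions, is studied in the shadow of the source. When the source and the observer are joined by a unique non-degenerate shortest path, a complete asymptotic expansion at the diffracted front is obtained. Its leading term is the one predicted by the theory of Friedlander and Keller. The boundary need not be analytic. The proof combines a complex dilation of the normal variable with a duality argument for the heat equation in complex time.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal O\subset\R^d$, $d\geq2$, be a bounded open convex set whose boundary $\Sigma$ is $\mathscr C^\infty$ and has positive principal curvatures. In $\Omega=\R^d\setminus\overline{\mathcal O}$, we consider $\mathscr L=-\Delta$ with the Dirichlet or the Neumann condition. We denote by $E(t,x,y)$, $G(k,x,y)$ and $p(t,x,y)$ the respective kernels of
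\[
\frac{\sin(t\sqrt{\mathscr L})}{\sqrt{\mathscr L}}\quad(t>0),\qquad(\mathscr L+k^2)^{-1}\quad(\Re k>0),\qquad e^{-t\mathscr L}\quad(\Re t>0).
\]
Fix $x,y\in\Omega$ such that the segment $[x,y]$ meets $\mathcal O$, and set $\ell=\dist(x,y)$, where $\dist$ is the path distance in $\overline\Omega$. The function $E(\cdot,x,y)$ is smooth and vanishes for $t\leq\ell$. We want to determine the signal received at $y$ just after the time $\ell$.

\subsection{Motivations}
A shortest path $\gamma:[0,\ell]\to\overline\Omega$ from $x$ to $y$, parametrized by arc length, is $\mathscr C^1$. It consists of a segment, a geodesic arc $\gamma([a,b])$ of $\Sigma$, and a second segment, with $0<a<b<\ell$; see \cite{ABB}. Let $\kappa=|\gamma''|>0$ be the curvature of the arc. Let $R$ be the matrix of the Jacobi operator of $\Sigma$ along the arc, in a parallel orthonormal frame of $(\gamma')^\perp$. The spreading of the neighbouring rays is measured by the $(d-2)\times(d-2)$ matrix $Y$ solving
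\begin{equation}\label{eq.jacobi}
Y''+\mathbf 1_{[a,b]}RY=0,\qquad Y(0)=0,\quad Y'(0)=\mathrm{Id}.
\end{equation}
When $d=2$, we put $\det Y=1$.

\begin{assumption}\label{ass}
The shortest path from $x$ to $y$ is unique, and $\det Y(\ell)\neq0$.
\end{assumption}

Lemma \ref{lem.riccati} shows that $\det Y(\ell)$ is then positive. Let $-\mu$ be the largest zero of $\Ai$ in the Dirichlet case, and of $\Ai'$ in the Neumann case. We set $I=\int_{-\mu}^\infty\Ai^2$ and
\begin{equation}\label{eq.constants}
\beta=\frac{\mu}{2^{1/3}}\int_a^b\kappa(s)^{\frac23}\dd s,\qquad
\mathsf C=\frac{1}{2^{1/3}\,I\,(\kappa(a)\kappa(b))^{1/6}\sqrt{a(\ell-b)\det Y(\ell)}}.
\end{equation}

The geometrical theory of diffraction, developed in the 1950s by Friedlander, Keller and Levy \cite{FK,F,LK,K}, asserts that the field at $y$ is carried by a wave creeping along $\gamma$. The constant $\beta$ gives its attenuation, and $\mathsf C$ collects the diffraction coefficients at the two grazing points and the spreading of the rays. These constants were found by formal expansions and by comparison with the cylinder and the sphere; see also \cite{BB}. The justification is delicate, because the creeping wave is smaller than the remainders of the $\mathscr C^\infty$ parametrices.

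For \emph{analytic} boundaries, the creeping singularities were analyzed in the Gevrey $3$ category by Lebeau \cite{L}; see also \cite{BLR,La}. For the \emph{planar} Dirichlet problem, Filippov and Zayaev justified the short-wave asymptotics of the Green function \cite{FZ,Z}. For smooth obstacles in higher dimension, Harg\'e and Lebeau \cite{HL} obtained \emph{upper bounds} of Gevrey $3$ type.

The parallel question for the heat equation goes back to Buslaev \cite{B}. The term of order $t^{-1/3}$ in $\ln p$ is studied in \cite{IK,Ha}. When both points are on the obstacle, so that no grazing transition occurs, the following is known.

\begin{theorem}[\cite{Hs}]\label{thm.hsu}
Consider the Neumann condition and two points of $\Sigma$ joined by a unique shortest geodesic, along which they are not conjugate. Then, with $[a,b]=[0,\ell]$ in the definition of $\beta$, the heat kernel between these points satisfies
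\[
\ln p=-\frac{\ell^2}{4t}-\beta\Big(\frac{\ell}{2t}\Big)^{\frac13}-\Big(\frac d2+\frac16\Big)\ln t+C_0+o(1),\qquad t\to0^+,
\]
for an explicit constant $C_0$.
\end{theorem}

To our knowledge, for a general smooth obstacle in dimension $d\geq3$, even the leading term of $E$ at the diffracted front had not been established. We obtain the full expansion in every dimension.

\subsection{Heuristics}
Let $h$ be a small parameter. The function $u(\tau,z)=p(h\tau/2,x,z)$ solves $\partial_\tau u=\frac h2\Delta u$, and its value at $(\ell,y)$ should be governed by its behavior near $(\tau,\gamma(\tau))$. For $\tau\in[a,b]$, let $r$ be the distance to $\Sigma$ and let $q$ be tangential coordinates centered at $\gamma(\tau)$. After the main exponential is factored out, the generator of the evolution is close to
\[
\Big(-\frac h2\partial_r^2+\frac{\kappa(\tau)r}{h}\Big)+\Big(-\frac h2\Delta_q-\frac{R(\tau)q\cdot q}{2h}\Big).
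\]
The first bracket is an Airy operator, whose lowest eigenvalue has integral $\beta h^{-1/3}$ over $[a,b]$. The second one is quadratic and produces $\det Y(\ell)$. One thus expects $G$ to behave like $e^{-\ell k-\beta k^{1/3}}$.

The inverse Laplace transform giving $E(\ell+T,x,y)$ then has a saddle point at the \emph{positive} number $k=(\beta/3T)^{3/2}$. For this reason, accurate information on $G$ is needed only in sectors $|\arg k|\leq\theta_0<\frac\pi2$. Near the imaginary axis, an upper bound with a non-optimal constant suffices.

\subsection{The main result}
The prediction holds as follows.

\begin{theorem}\label{thm.wave}
Under Assumption \ref{ass}, there are numbers $e_j$ such that, as $T\to0^+$,
\[
E(\ell+T,x,y)\sim\frac{3\,\mathsf C}{4(2\pi)^{d/2}\sqrt{\pi\beta}}\Big(\frac{\beta}{3T}\Big)^{\frac{3d-5}{4}}\exp\Big(-\frac{2(\beta/3)^{3/2}}{\sqrt T}\Big)\Big(1+\sum_{j\geq1}e_jT^{\frac j2}\Big).
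\]
\end{theorem}

\begin{remark}~
\begin{enumerate}[\rm(i)]
\item Here and below, $\sim$ means that the quotient of the left-hand side by the explicit prefactor has the last bracket as its asymptotic expansion.
\item For the unit ball centered at $0$, Assumption \ref{ass} holds unless $0\in[x,y]$, and $\det Y(\ell)=|x\wedge y|^{d-2}$.
\item The theorem concerns the first arrival. Later creeping waves and points where $\det Y(\ell)=0$ are not treated.
\end{enumerate}
\end{remark}

\subsection{Related expansions and consequences}
On the way, we prove Keller's formula at complex frequencies, and a counterpart of Theorem \ref{thm.hsu} for exterior points, to all orders and in complex time.

\begin{theorem}\label{thm.sector}
Let $0<\theta_0<\frac\pi2$. Under Assumption \ref{ass}, there are numbers $p_j$ and $g_j$ such that
\begin{align}
p\Big(\frac{h\ell}{2},x,y\Big)&\sim\frac{\mathsf C\,h^{2/3}}{\sqrt\ell\,(2\pi h)^{(d+1)/2}}\,e^{-\frac{\ell}{2h}-\beta h^{-1/3}}\Big(1+\sum_{j\geq1}p_jh^{\frac j3}\Big),\label{eq.heat}\\
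G(k,x,y)&\sim\frac{\mathsf C}{2(2\pi)^{d/2}}\,k^{\frac d2-\frac53}\,e^{-\ell k-\beta k^{1/3}}\Big(1+\sum_{j\geq1}g_jk^{-\frac j3}\Big),\label{eq.green}
\end{align}
uniformly as $h\to0$ with $|\arg h|\leq\theta_0$, and as $k\to\infty$ with $|\arg k|\leq\theta_0$.
\end{theorem}

We do not claim \eqref{eq.green} at real frequencies, that is, for $k=-iN$ with $N>0$. We do get a lower bound there, with Keller's constant.

\begin{corollary}\label{cor}
Under Assumption \ref{ass}, near $t=\ell$, the function $E(\cdot,x,y)$ belongs to the Gevrey class of order $3$ and to none of smaller order. Moreover, the outgoing Green function satisfies
\[
\limsup_{N\to+\infty}\ N^{\frac53-\frac d2}\,e^{\frac{\sqrt3}{2}\beta N^{1/3}}\,|G(-iN+0,x,y)|\geq\frac{\mathsf C}{2(2\pi)^{d/2}}.
\]
\end{corollary}

\subsection{Organization and strategy}
Section \ref{sec.dilation} gives an upper bound on $G$ in a half-plane. This bound is essentially due to \cite{HL}, and we prove it in the form we need. It rests on the complex dilation of the distance to the boundary \cite{HL,SZ}, in which the Laplacian is analytic even if $\Sigma$ is not. As in \cite{HKR}, we implement the dilation through a holomorphic family of sesquilinear forms and follow it by an Agmon estimate.

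In Section \ref{sec.localization}, we localize the heat kernel near the arc and prove an energy inequality with the exact Airy rate. This bounds the solution by its expected size, up to a fixed power of $h$.

Section \ref{sec.creeping} contains the main argument. We construct quasimodes for the forward and backward equations by the boundary layer method of \cite{BB}. The pairing of the true solution with a backward quasimode is almost conserved. We compute it slightly \emph{before} the grazing point, where the obstacle can be ignored, so that no parametrix in the penumbra is required. These pairings determine the solution in a weak sense, and the energy inequality turns this into an approximation in norm. Section \ref{sec.proofs} concludes by two Laplace transforms.

Throughout, $m_0$ is an exponent which may increase from line to line, but \emph{never depends on the order $J$ at which an expansion is truncated}. The exponent $m$ and the constants $c,C>0$ may depend on $J$. All estimates are uniform in the sectors of Theorem \ref{thm.sector}. For $z\in\overline\Omega$, we denote by $\pi(z)$ the nearest point of $\Sigma$, and by $\mathbf n(z)$ the unit normal at $\pi(z)$ pointing into $\Omega$.

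\section{The analytic dilation}\label{sec.dilation}

Assumption \ref{ass} is not used in this section, whose purpose is the following estimate.

\begin{proposition}\label{prop.shadow}
For $\Re k\geq1$, we have $|G(k,x,y)|\leq Ce^{-\ell\Re k-c|k|^{1/3}}$.
\end{proposition}

\subsection{Rough bounds}
Let $p_0$ be the heat kernel of $\R^d$. We use the finite speed of propagation as in \cite{CGT}.

\begin{lemma}\label{lem.rough}
For $|\arg t|\leq\theta_0$ and $z\in\overline\Omega$,
\begin{align}
|p(t,x,z)|+|\nabla_zp(t,x,z)|&\leq C(\langle z\rangle+|t|^{-1})^{m_0}\big|e^{-\dist(x,z)^2/4t}\big|,\label{eq.gauss}\\
|(p-p_0)(t,x,z)|&\leq C(\langle z\rangle+|t|^{-1})^{m_0}\big|e^{-|x-\pi(z)|^2/4t}\big|.\label{eq.reflected}
\end{align}
For $\Re k\geq1$, locally uniformly in $z\in\overline\Omega\setminus\{x\}$,
\begin{equation}\label{eq.roughG}
|G(k,x,z)|+|\nabla_zG(k,x,z)|\leq C|k|^{m_0}e^{-\dist(x,z)\Re k}.
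\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal C(\sigma,z)$ be the kernel of $\cos(\sigma\sqrt{\mathscr L})$ at $(x,z)$. For an even Schwartz function $\phi$, the integral $\int\phi\,\mathcal C\dd\sigma$ is the kernel of $\widehat\phi(\sqrt{\mathscr L})$. By the spectral theorem, elliptic regularity and Sobolev embedding, this kernel and its gradient are bounded by $C\sum_{j\leq m_0}\|\phi^{(j)}\|_{L^1}$. The same holds for the free kernel $\mathcal C_0$.

The distribution $\mathcal C$ vanishes for $|\sigma|<D:=\dist(x,z)$. To get \eqref{eq.gauss}, take $\phi=(4\pi t)^{-1/2}e^{-\sigma^2/4t}$ and cut it off just inside $(-D,D)$, over a length $\min(1,|t|)/(1+D)$. No cutoff is needed if $D$ is less than twice this length. To get \eqref{eq.roughG}, do the same with $\phi=(2k)^{-1}e^{-k|\sigma|}$ and the length $c/|k|$.

Finally, $\mathcal C-\mathcal C_0$ solves the wave equation with zero Cauchy data, and its boundary data at $z'\in\Sigma$ vanish for $|\sigma|<|x-z'|$. It therefore vanishes for $|\sigma|<\min_{z'\in\Sigma}(|x-z'|+|z'-z|)$. By convexity, $|z'-z|\geq|z'-\pi(z)|$, so this minimum is at least $|x-\pi(z)|$. The same cutoff argument gives \eqref{eq.reflected}.
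\end{proof}

\subsection{A larger obstacle}
The dilation must leave $x$ and $y$ fixed, so we first enlarge $\mathcal O$. Place the origin in $[x,y]\cap\mathcal O$ and let $e=x/|x|=-y/|y|$. Let $H>0$, $H_x$ and $H_y$ be the support functions of $\mathcal O$ and of two small balls centered at $x$ and $y$. Take a smooth convex function $\Xi$ equal to $\max(1,t)$ for $|t-1|\geq\frac14$. Define $H_1=H\,\Xi(H_x/H)$ on $\{\mathbf n\cdot e\geq0\}$ and $H_1=H\,\Xi(H_y/H)$ on $\{\mathbf n\cdot e\leq0\}$.

Near $\{\mathbf n\cdot e=0\}$ we have $H_1=H$. On the first half-space, with $t=H_x/H$,
\[
\nabla^2H_1\geq(\Xi-t\Xi')\nabla^2H+\Xi'\,\nabla^2H_x,
\]
where the two coefficients are non-negative and do not vanish together. The other half-space is similar. Hence $H_1$ is the support function of a smooth convex body $\mathcal O_1$ with positive curvatures, which contains $\mathcal O$ and the two balls. For some $\delta_1>0$, its boundary agrees with $\Sigma$ on the \emph{belt} $\{|\mathbf n\cdot e|<3\delta_1\}$.

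The normal half-lines issued from the belt lie outside $\mathcal O_1$. Since $\mathbf n(z)\cdot z>0$ on $\Omega$, it follows that $\mathbf n(x)\cdot e\geq3\delta_1$ and $\mathbf n(y)\cdot e\leq-3\delta_1$. Let $\phi$ be a smooth function of $\mathbf n(z)\cdot e$, equal to $1$ above $\delta_1$ and to $0$ below $-\delta_1$. With $G_x=G(k,x,\cdot)$ and $G_y=G(k,y,\cdot)$, Green's formula reads
\begin{equation}\label{eq.flux}
G(k,x,y)=\int_\Omega\nabla\phi\cdot(G_y\nabla G_x-G_x\nabla G_y)\dd z.
\end{equation}

\subsection{The dilated form}
Outside $\mathcal O_1$, use the normal coordinates $(z',r)\in\partial\mathcal O_1\times\R_+$. Let $\nabla'$ be the gradient on $\partial\mathcal O_1$, let $\mathsf W>0$ be the Weingarten map, and let $\mathsf j_1=\det(1+r\mathsf W)$. Then
\[
-\mathsf j_1^{1/2}\Delta\,\mathsf j_1^{-1/2}=-\partial_r^2-\operatorname{div}'(1+r\mathsf W)^{-2}\nabla'+\mathsf V(z',r),
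\]
where $\mathsf V$ is holomorphic and bounded for $\Re r\geq0$. Write $Df=(\partial_rf,(1+r)^{-1}\nabla'f)$. On $\mathcal H=\{f\in L^2(\mathrm dz'\mathrm dr):Df\in L^2\}$, consider
\[
\mathfrak q_\zeta(f,g)=\iint\Big(\zeta^{-2}\partial_rf\,\overline{\partial_rg}+(1+\zeta r\mathsf W)^{-2}\nabla'f\cdot\overline{\nabla'g}+\big(\mathsf V(z',\zeta r)+k^2\big)f\bar g\Big)+\frac1{2\zeta}\int_{r=0}(\operatorname{tr}\mathsf W)f\bar g.
\]
For $\zeta>0$, the function $U_x^\zeta(z',r)=(\mathsf j_1^{1/2}G_x)(z',\zeta r)$ has a trace independent of $\zeta$, and $\mathfrak q_\zeta(U_x^\zeta,g)=0$ for all $g\in\mathcal H$ with zero trace. In the Dirichlet case, the trace of $U_x^\zeta$ vanishes on the belt. In the Neumann case, $\mathfrak q_\zeta(U_x^\zeta,g)=0$ also holds for all $g$ supported over the belt. We define $U_y^\zeta$ in the same way. Then \eqref{eq.flux} becomes
\begin{equation}\label{eq.flux2}
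G(k,x,y)=\zeta\iint(1+\zeta r\mathsf W)^{-2}\nabla'\phi\cdot\big(U_y^\zeta\nabla'U_x^\zeta-U_x^\zeta\nabla'U_y^\zeta\big).
\end{equation}

Let $k=1-iN$ with $N$ large, so that $k^2=1-N^2-2iN$. For $\frac12\leq|\zeta|\leq2$ and $0\leq\arg\zeta\leq\frac\pi8$, the number $\zeta^{-2}$ and the eigenvalues of $(1+\zeta r\mathsf W)^{-2}$ have arguments in $[-\frac\pi4,0]$. Thus, if $f$ has zero trace,
\[
N^{-1}\Re\mathfrak q_\zeta(f,f)-\Im\mathfrak q_\zeta(f,f)\geq cN^{-1}\|Df\|^2+\tfrac N2\|f\|^2.
\]
By the Lax--Milgram theorem, $U_x^\zeta$ and $U_y^\zeta$ extend holomorphically, with values in $\mathcal H$, to a neighborhood of this set of parameters. Their traces are controlled by \eqref{eq.roughG}, so their norms are $\mathscr O(N^{m_0})$ on this set. The weak equations and \eqref{eq.flux2} persist by analytic continuation.

We now fix $\zeta=e^{i\pi/8}$, write $\mathfrak q=\mathfrak q_\zeta$, and let $\varrho=\min(r,1)$.

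\begin{lemma}\label{lem.coercive}
For $N$ large and $f\in\mathcal H$,
\[
\mathcal E(f):=\|Df\|^2+N^2\|f\|^2\leq CN^{\frac23}\big(|\mathfrak q(f,f)|+|\mathfrak q(f,\varrho f)|\big).
\]
\end{lemma}

\begin{proof}
The boundary term is $\mathscr O(\|f\|\|\partial_rf\|)$, and $-\Im(1+\zeta r\mathsf W)^{-2}\geq c\varrho(1+r)^{-2}$. Hence
\[
-\Im\mathfrak q(f,f)\geq c\big(\|\partial_rf\|^2+\|\varrho^{1/2}Df\|^2+\|f\|^2\big).
\]
This controls every term of $\mathfrak q(f,\varrho f)$ except $k^2\|\varrho^{1/2}f\|^2$. Consequently,
\[
\|\partial_rf\|^2+N^2\|\varrho^{1/2}f\|^2\leq C\big(|\mathfrak q(f,f)|+|\mathfrak q(f,\varrho f)|\big).
\]
The left-hand side is at least $cN^{4/3}\|f\|^2$, as one sees by rescaling $r$ by $N^{2/3}$. Finally, the real part of $\mathfrak q$ gives $\|Df\|^2\leq C|\mathfrak q(f,f)|+CN^2\|f\|^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.shadow}}
Let $\psi:\partial\mathcal O_1\to[0,1]$ be smooth, supported in the belt and equal to $1$ for $|\mathbf n\cdot e|\leq2\delta_1$. Let $U$ be $U_x^\zeta$ or $U_y^\zeta$. For $0<\alpha<1$, set $\varphi=e^{\alpha N^{1/3}\psi}-1$ and $f=\varphi U$. We have $\mathfrak q(U,\varphi^2U)=\mathfrak q(U,\varrho\varphi^2U)=0$. Commuting $\varphi$ with $\nabla'$, we get
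\[
|\mathfrak q(f,f)|+|\mathfrak q(f,\varrho f)|\leq C\|U\nabla'\varphi\|\big(\|U\nabla'\varphi\|+\|Df\|\big).
\]
Since $\|U\nabla'\varphi\|\leq C\alpha N^{1/3}(\|f\|+\|U\|)$, Lemma \ref{lem.coercive} yields $\mathcal E(f)\leq C\alpha(\mathcal E(f)+N^2\|U\|^2)$. For $\alpha$ small, the norms of $U$ and $DU$ on the support of $\nabla'\phi$ are therefore $\mathscr O(N^{m_0}e^{-\alpha N^{1/3}})$.

By \eqref{eq.flux2} and complex conjugation, $|G(k,x,y)|\leq Ce^{-\alpha|k|^{1/3}}$ on the line $\Re k=1$. The function $e^{\ell k+\alpha k^{1/3}}G(k,x,y)$ is thus bounded on this line, and it is $\mathscr O(e^{C|k|^{1/3}})$ on its right by \eqref{eq.roughG}. The Phragm\'en--Lindel\"of principle concludes the proof. \qed

\section{Localization estimates}\label{sec.localization}

From now on, Assumption \ref{ass} is in force. We write $n=d-1$ and
\[
h=\eps^6\omega,\qquad\omega=e^{i\theta},\quad|\theta|\leq\theta_0,\qquad u(\tau,z)=p\Big(\frac{h\tau}2,x,z\Big),\qquad P=\partial_\tau-\frac h2\Delta,
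\]
with $\eps>0$ small. Thus $Pu=0$.

\subsection{An Agmon weight}
Prolong the arc $\gamma([a,b])$ slightly as a geodesic of $\Sigma$, and extend $\kappa$ and $R$ accordingly. Near the arc, a point $z$ is described by $r=|z-\pi(z)|$ and by the Fermi coordinates $(s,q')\in\R\times\R^{d-2}$ of $\pi(z)$. At time $\tau$, we use $q=(s-\tau,q')\in\R^n$ and the tube $\mathcal T_\delta=\{|q|\leq\delta,\ r\leq\delta\}$. We regard $R$ as an $n\times n$ matrix with zero first row and column.

The Euclidean metric has the form $\mathrm dr^2+g_{jk}\mathrm dq_j\mathrm dq_k$. Its inverse and its volume density $\mathsf j$ satisfy
\begin{equation}\label{eq.metric}
\begin{gathered}
g^{jk}=\delta^{jk}+\mathscr O(r+|q|^2),\qquad\mathsf j=1+\mathscr O(r+|q|^2),\\
g^{11}=1-2\kappa(\tau)r+R(\tau)q\cdot q+\mathscr O\big((r+|q|)(r+|q|^2)\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem.riccati}
There exist $\eta>0$ and a smooth real symmetric matrix $Z(\tau)$, defined near $[a,b]$, such that
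\begin{equation}\label{eq.riccati}
Z'+Z^2+R=-\eta,\qquad Z(a)<\frac1a,\qquad Z(b)>-\frac1{\ell-b}.
\end{equation}
Moreover, $Y$ is invertible on $[a,b]$ and $\det Y(\ell)>0$.
\end{lemma}

\begin{proof}
On $H^1([a,b];\R^n)$, consider the index form
\[
\mathcal J(V)=\frac{|V(a)|^2}{a}+\frac{|V(b)|^2}{\ell-b}+\int_a^b\big(|V'|^2-RV\cdot V\big)\dd\tau.
\]
Let $\gamma_t$ be the curve on $\Sigma$ given by $q=tV(\tau)$. The segment from $\gamma_t(a)$ to $x$ makes an angle $\mathscr O(t)$ with $\Sigma$, so it meets $\mathcal O$ at most in a chord of length $\mathscr O(t)$. Replacing this chord by a geodesic of $\Sigma$, we find $\dist(x,\gamma_t(a))=|x-\gamma_t(a)|+\mathscr O(t^3)$. The same holds at the other end. Hence
\[
\ell\leq\frac{\dist(x,\gamma_t(a))^2}{a}+\int_a^b|\gamma_t'|^2\dd\tau+\frac{\dist(\gamma_t(b),y)^2}{\ell-b}=\ell+t^2\mathcal J(V)+\mathscr O(t^3),
\]
and $\mathcal J\geq0$. If $\mathcal J(V)=0$, the Euler--Lagrange equations show that $V$ extends to a solution of $V''+\mathbf 1_{[a,b]}RV=0$ vanishing at $0$ and $\ell$. Assumption \ref{ass} forces $V=0$. By compactness, $\mathcal J$ is coercive.

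For small $\eta\geq0$, the form $\mathcal J_\eta=\mathcal J-\eta|V(a)|^2-\eta\int|V|^2$ is then positive definite. Let $A''+(R+\eta)A=0$, $A(a)=\mathrm{Id}$ and $A'(a)=a^{-1}-\eta$. If $A(\tau)e=0$ for some $\tau\in[a,b]$, then $\mathcal J_\eta(\mathbf 1_{[a,\tau]}Ae)=0$, so $e=0$. Thus $Z=A'A^{-1}$ is well defined and symmetric, and it solves the Riccati equation. The condition at $b$ follows from
\[
\mathcal J_\eta(Ae)=\big(Z(b)+(\ell-b)^{-1}\big)A(b)e\cdot A(b)e.
\]
Taking $\eta>0$ gives \eqref{eq.riccati}. Taking $\eta=0$, for which $aA=\operatorname{diag}(\tau,Y)$, gives the last assertion, because $Y(\ell)=Y(b)+(\ell-b)Y'(b)$.
\end{proof}

Fix $\tau_*=\frac{a+b}2$ and $a_1\in(a,\tau_*)$. We set
\[
S=s-\frac\tau2+\frac12Z(\tau)q\cdot q,\qquad S_K=S-K(\tau)r^2,
\]
where $K\geq0$ is smooth and vanishes on $[a_1,b]$. By \eqref{eq.metric} and \eqref{eq.riccati}, with $\partial_\tau$ taken at fixed $z$,
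\begin{equation}\label{eq.HJ}
\partial_\tau S_K+\frac12|\nabla S_K|^2=-\kappa(\tau)r-\frac\eta2|q|^2+\mathscr O\big((r+|q|)(r+|q|^2)\big).
\end{equation}
The same formula holds for $S$. At $\tau=a$,
\[
\frac{|z-x|^2}{2a}-S=\frac12\big(a^{-1}-Z(a)\big)q\cdot q+\mathscr O(r|q|+r^2+|q|^3).
\]
We choose $K(a)$ so large that, near $\gamma(a)$,
\begin{equation}\label{eq.initial}
\frac{|z-x|^2}{2a}-S_K(a,z)\geq c(|q|^2+r^2).
\end{equation}

\begin{lemma}\label{lem.weight}
If $\delta$ is small, then $S_K(\tau,z)<\dist(x,z)^2/2\tau$ for all $\tau\in[a,b]$ and $z\in\mathcal T_\delta\setminus\{\gamma(\tau)\}$.
\end{lemma}

\begin{proof}
Let $\gamma_z:[0,\tau]\to\overline\Omega$ be a shortest path from $x$ to $z$ with constant speed. By Ascoli's theorem and the uniqueness of $\gamma$, the difference $\gamma_z-\gamma$ tends uniformly to $0$ with $\delta$. On $[a,\tau]$, we can therefore use \eqref{eq.HJ} to get
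\[
\frac{\mathrm d}{\mathrm d\sigma}S_K(\sigma,\gamma_z(\sigma))\leq\partial_\tau S_K+\frac12|\nabla S_K|^2+\frac12|\gamma_z'|^2\leq\frac12|\gamma_z'|^2-c(r+|q|^2).
\]
Integrate, and use \eqref{eq.initial} together with $|\gamma_z(a)-x|^2\leq a\int_0^a|\gamma_z'|^2$. Since $z\neq\gamma(\tau)$, this gives $S_K(\tau,z)<\frac12\int_0^\tau|\gamma_z'|^2=\dist(x,z)^2/2\tau$.
\end{proof}

\subsection{The rescaled operator}
Let $\nu=(2\kappa(\tau))^{1/3}$ and $\lambda=\nu^2/2$, so that $\beta=\mu\int_a^b\lambda$. We introduce the variables $(\xi,\rho)$ and the weight $\mathsf e$ by
\[
q=\eps^3\xi,\qquad r=\frac{\eps^4\rho}{\nu(\tau)},\qquad\mathsf e=\exp\Big(-\frac Sh-\frac{\mu}{h^{1/3}}\int_a^\tau\lambda\Big).
\]
For a function $v(\tau,\xi,\rho)$, we have $P(\nu^{1/2}\mathsf e\,v)=\nu^{1/2}\mathsf e\,(\partial_\tau+\mathscr M)v$, where
\begin{equation}\label{eq.M}
\begin{split}
\mathscr M={}&-\frac h2\Delta-\frac1h\Big(\partial_\tau S+\frac12|\nabla S|^2\Big)-\frac{\mu\lambda}{h^{1/3}}\\
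&+\nabla S\cdot\nabla-\partial_{q_1}+\frac12\Delta S+\frac{\nu'}{\nu}\Big(\rho\partial_\rho+\frac12\Big).
\end{split}
\end{equation}
The bracket on the first line is the one computed in \eqref{eq.HJ}. Similarly, $-\partial_\tau-\frac h2\Delta$ is conjugated by $\nu^{1/2}\mathsf e^{-1}$ into $-\partial_\tau+\mathscr M^\sharp$, where $\mathscr M^\sharp$ is obtained by changing the sign of the second line. Both conjugations preserve the boundary condition. We use the bilinear pairing
\[
[v,w]=\iint vw\,\mathsf j\dd\xi\dd\rho=\eps^{-3n-4}\int_\Omega(\nu^{1/2}\mathsf e\,v)(\nu^{1/2}\mathsf e^{-1}w)\dd z.
\]
If $v$ and $w$ satisfy the boundary condition and one of them is supported in the tube, Green's formula gives
\begin{equation}\label{eq.pairing}
\frac{\mathrm d}{\mathrm d\tau}[v,w]=[(\partial_\tau+\mathscr M)v,w]-[v,(-\partial_\tau+\mathscr M^\sharp)w].
\end{equation}

By \eqref{eq.metric} and \eqref{eq.HJ}, the Taylor expansion of $\mathscr M$ in $\eps$ is
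\begin{equation}\label{eq.expansion}
\eps^{-2}\lambda\mathscr A+\sum_{j\geq0}\eps^j\mathscr M_j,\qquad\mathscr M_0=\mathscr H+\frac{\nu'}\nu\Big(\rho\partial_\rho+\frac12\Big),
\end{equation}
where the $\mathscr M_j$ are differential operators with coefficients polynomial in $(\xi,\rho)$, and
\[
\mathscr A=-\omega\partial_\rho^2+\bar\omega\rho-\omega^{-\frac13}\mu,\qquad
\mathscr H=-\frac\omega2\Delta_\xi+Z\xi\cdot\nabla_\xi+\frac12\operatorname{tr}Z+\frac{\bar\omega\eta}2|\xi|^2.
\]
The expansion of $\mathscr M^\sharp$ has the same form, with $\mathscr M_0$ replaced by its transpose.

We realize $\mathscr A$ on $L^2(\R_+)$ with our boundary condition. Its form domain $\mathcal X$ has the squared norm $\|f'\|^2+\|(1+\rho)^{1/2}f\|^2$. In the variable $X=\omega^{-2/3}\rho-\mu$, we have $\mathscr A=\omega^{-1/3}(-\partial_X^2+X)$. The function
\[
\Psi(\rho)=\omega^{-\frac13}I^{-\frac12}\Ai(X)
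\]
satisfies the boundary condition, $\mathscr A\Psi=0$ and, by rotation of the contour, $\int_0^\infty\Psi^2\dd\rho=1$. We let $\Pi f=\Psi\int_0^\infty f\Psi\dd\rho$ and $\Pi'=\mathrm{Id}-\Pi$. The operator $\mathscr A$ is not accretive when $\theta\neq0$, so we pass to a Lyapunov norm.

\begin{lemma}\label{lem.B}
There is a bounded selfadjoint operator $B\geq\frac12$ on $L^2(\R_+)$, also bounded on $\mathcal X$, such that $B\Psi\in\mathbb C\overline\Psi$ and
\[
\Re\langle\mathscr Af,Bf\rangle\geq c\|\Pi'f\|_{\mathcal X}^2\qquad\text{for all }f\in\operatorname{Dom}(\mathscr A).
\]
\end{lemma}

\begin{proof}
The operator $\mathscr A$ is $m$-sectorial with compact resolvent, and $\Re\langle\mathscr Af,f\rangle\geq c\|f\|^2_{\mathcal X}-C\|f\|^2$. Solving the Airy equation, we find that its eigenvalues are the numbers $\omega^{-1/3}(\mu_j-\mu)$, where $-\mu_j$ runs over the zeros of $\Ai$ or $\Ai'$. These zeros are real, so the non-zero eigenvalues have real part at least $c>0$. Since $\int\Psi^2\neq0$, the eigenvalue $0$ is algebraically simple, with Riesz projector $\Pi$.

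The semigroup is analytic. Hence $Q_t=e^{-t\mathscr A}\Pi'$ satisfies $\|Q_t\|\leq Ce^{-ct}$ and $\|Q_t^*\|_{L^2\to\mathcal X}\leq Ct^{-1/2}e^{-ct}$. These bounds are uniform in $\theta$, by continuity of the forms. The operator $B_1=\int_0^\infty Q_t^*Q_t\dd t$ thus maps $L^2$ to $\mathcal X$, and it satisfies $B_1\Psi=0$ and $2\Re\langle\mathscr Af,B_1f\rangle=\|\Pi'f\|^2$. We take $B=\Pi^*\Pi+(\Pi')^*\Pi'+C_1B_1$ with $C_1$ large.
\end{proof}

\subsection{The energy inequality}
From now on, $\|\cdot\|$ is the $L^2$ norm in the rescaled variables. The operators $B$ and $\Pi$ act on $\rho$ only.

\begin{proposition}\label{prop.energy}
Let $\delta$ and $\eps$ be small, and let $\mathscr M_K$ be given by \eqref{eq.M} with $S_K$ in place of $S$. Let $V$ be smooth, supported in $\mathcal T_\delta$, and satisfy the boundary condition. Set
\[
\mathcal N=\langle BV,V\rangle,\qquad\mathcal D=\eps^{-2}\|\Pi'V\|^2_{L^2(\R^n;\mathcal X)}+\|\nabla_\xi V\|^2+\|\xi V\|^2.
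\]
Then, for $\tau\in[a,b]$,
\[
\mathcal N'+c\,\mathcal D\leq C\mathcal N+C\|(\partial_\tau+\mathscr M_K)V\|^2.
\]
\end{proposition}

\begin{proof}
The operator $\mathscr H$ commutes with $B^{1/2}$, and $Z\xi\cdot\nabla_\xi+\frac12\operatorname{tr}Z$ is skew-symmetric. With Lemma \ref{lem.B}, this gives $\Re\langle(\eps^{-2}\lambda\mathscr A+\mathscr H)V,BV\rangle\geq c\,\mathcal D$.

By \eqref{eq.metric} and \eqref{eq.HJ}, on $\mathcal T_\delta$ the remainder $\mathscr E=\mathscr M_K-\eps^{-2}\lambda\mathscr A-\mathscr H$ is a sum of terms
\[
\partial_\xi\,\mathscr O(\delta)\,\partial_\xi,\qquad\mathscr O(\eps+\eps\rho+\delta|\xi|)\,\partial_\xi,\qquad\mathscr O(\eps^2+\rho)\,\partial_\rho,\qquad\mathscr O(1+\eps^2\rho^2+\eps\rho|\xi|+\delta|\xi|^2).
\]
On $\mathcal T_\delta$, we have $\eps\rho\leq C\sqrt\delta\,\eps^{-1}\sqrt\rho$. Split $V=\Pi V+\Pi'V$. Since $\Psi$ and $B\Psi$ decay rapidly and $B$ is bounded on $\mathcal X$,
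\[
\|\eps\rho V\|+\|\eps\rho\,\mathbf 1_{\mathcal T_\delta}BV\|\leq C\eps\|V\|+C\sqrt\delta\,\mathcal D^{\frac12}.
\]
The same splitting gives
\[
|\langle\mathscr O(\rho)\partial_\rho V,BV\rangle|\leq C\|V\|^2+C\eps^{-1}\|\partial_\rho\Pi'V\|\,\|\eps\rho\,\mathbf 1_{\mathcal T_\delta}BV\|.
\]
The other terms are estimated by the Cauchy--Schwarz inequality, after an integration by parts in $\xi$ for the first one. Altogether, $|\langle\mathscr EV,BV\rangle|\leq C(\sqrt\delta+\eps)\mathcal D+C\|V\|^2$, with $C$ independent of $\delta$. The result follows from $\mathcal N'=2\Re\langle\partial_\tau V,BV\rangle$.
\end{proof}

We fix such a $\delta$. Let $\chi_0\in\mathscr C_0^\infty([0,2))$ be equal to $1$ on $[0,1]$, and define
\[
\chi=\chi_0(2|q|/\delta)\,\chi_0(2r/\delta),\qquad v=(2\pi ha)^{\frac d2}\,\nu^{-\frac12}\,\mathsf e^{-1}u.
\]
Then $(\partial_\tau+\mathscr M)v=0$, and $e^{-Kr^2/h}\chi v$ satisfies the boundary condition.

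\begin{corollary}\label{cor.apriori}
Uniformly for $\tau\in[a,b]$,
\[
\|(\partial_\tau+\mathscr M_K)(e^{-Kr^2/h}\chi v)\|=\mathscr O(\eps^\infty),\qquad\|e^{-Kr^2/h}\chi v\|\leq C\eps^{-m_0}.
\]
\end{corollary}

\begin{proof}
On the support of the derivatives of $\chi$, Lemma \ref{lem.weight} gives $S_K\leq\dist(x,\cdot)^2/2\tau-c$. By \eqref{eq.gauss}, the first norm is thus $\mathscr O(\eps^{-m_0}e^{-c\eps^{-6}+C\eps^{-2}})$. The second bound holds at $\tau=a$ by \eqref{eq.gauss} and \eqref{eq.initial}. Proposition \ref{prop.energy} and Gr\"onwall's lemma propagate it.
\end{proof}

\section{Analysis of the creeping wave}\label{sec.creeping}

In this section, we show that $\chi v$ agrees with a quasimode to all orders at the time $\tau_*$; see Proposition \ref{prop.main}.

\subsection{Quasimodes}
Let $\mathcal R$ be the linear span of the functions $\rho\mapsto\Ai^{(j)}(X)$, $j\geq0$. The identity
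\[
(\partial_X^2-X)\Ai^{(j)}=j\,\Ai^{(j-1)}
\]
shows that $\mathcal R$ is stable under multiplication by $\rho$, and that $\mathscr A$ maps $\mathcal R$ onto itself. For $f\in\mathcal R$, the integral $\int\Psi\mathscr Af=\omega(f'\Psi-f\Psi')(0)$ vanishes exactly when $f$ satisfies the boundary condition. Let $\mathcal R_0$ consist of the $f\in\mathcal R$ which satisfy the boundary condition and $\Pi f=0$. Then
\begin{equation}\label{eq.bijection}
\mathscr A:\mathcal R_0\to\mathcal R\cap\ker\Pi\quad\text{is bijective.}
\end{equation}
By the asymptotics of $\Ai$, each element of $\mathcal R$ is bounded by a multiple of
\[
\mathcal W(\rho)=\exp\Big(-\frac23\rho^{\frac32}\cos\theta+(\mu+1)\sqrt\rho\Big).
\]

A \emph{forward formal solution} is a series $w=\sum_{j\geq0}\eps^jw_j$ annihilated by $\partial_\tau+\mathscr M$ in the sense of \eqref{eq.expansion}, with
\[
w_j=F_j\otimes\Psi+w_j^\circ,\qquad F_j\in\mathscr C^\infty_\tau(\mathcal S(\R^n)),\quad w_j^\circ\in\mathscr C^\infty_\tau(\mathcal S(\R^n))\otimes\mathcal R_0.
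\]
The tensor products are algebraic. We call $F=\sum\eps^jF_j$ the \emph{profile} of $w$. Backward formal solutions $w^\sharp$, with profile $F^\sharp$, are defined in the same way from $-\partial_\tau+\mathscr M^\sharp$. The associated quasimodes are
\[
w^J=\chi_\eps\sum_{j\leq J+1}\eps^jw_j,\qquad w^{\sharp J}=\chi_\eps\sum_{j\leq J+1}\eps^jw^\sharp_j,\qquad\chi_\eps=\chi_0(\eps^{\frac14}|\xi|)\,\chi_0(\eps^{\frac14}\rho).
\]
They satisfy the boundary condition. We let $\|f\|_m=\|(1-\Delta_\xi+|\xi|^2)^{m/2}f\|$, and we fix $a_0<a$ close to $a$.

\begin{lemma}\label{lem.quasi}~
\begin{enumerate}[\rm(i)]
\item Each series $F(a)$ with coefficients in $\mathcal S(\R^n)$ determines a unique forward formal solution on $[a,b]$. It satisfies
\[
|w^J|+\eps^{-J}|(\partial_\tau+\mathscr M)w^J|\leq C\langle\xi\rangle^{-n}\mathcal W(\rho).
\]
\item For $\sigma\in[a_1,b]$ and $f\in\mathcal S(\R^n)$, there is a unique backward formal solution on $[a_0,\sigma]$ with $F^\sharp(\sigma)=f$. For some $m=m(J)$, uniformly in $\sigma$ and $f$,
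\[
|w^{\sharp J}|+\eps^{-J}|(-\partial_\tau+\mathscr M^\sharp)w^{\sharp J}|\leq C\|f\|_m\langle\xi\rangle^{-n}\mathcal W(\rho).
\]
\item Each $\partial_\tau^lw_j(\tau)$ is a finite sum of terms $(QF_i(\tau))\otimes g$ with $i\leq j$. Here $g\in\mathcal R$, $Q$ is a differential operator in $\xi$ with polynomial coefficients, and neither depends on the solution. The same holds for $w^\sharp$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two equations give $w_0^\circ=w_1^\circ=0$. The equation of order $\eps^j$ is
\[
\lambda\mathscr Aw^\circ_{j+2}+(\partial_\tau+\mathscr M_0)w_j+\sum_{1\leq i\leq j}\mathscr M_iw_{j-i}=0.
\]
Since $\int\Psi(\rho\partial_\rho+\frac12)\Psi=0$, its solvability condition is
\[
(\partial_\tau+\mathscr H)F_j=-\int_0^\infty\Psi\Big(\mathscr M_0w_j^\circ+\sum_{1\leq i\leq j}\mathscr M_iw_{j-i}\Big)\dd\rho.
\]
This parabolic equation is well posed forward in time in $\mathcal S(\R^n)$. Indeed, $\mathscr H$ is coercive, and its commutators with $\xi$ and $\nabla_\xi$ are linear in $(\xi,\nabla_\xi)$, so Gr\"onwall's lemma controls every norm $\|\cdot\|_m$, uniformly in the initial time. Once $F_j$ is known, \eqref{eq.bijection} gives $w^\circ_{j+2}$. The backward construction is identical. Assertion (iii) follows by induction, the equation for $F_j$ being used to eliminate the time derivatives.

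The Taylor remainders of the coefficients of $\mathscr M$ and $\mathscr M^\sharp$ are bounded by the corresponding power of $\eps$ times a polynomial in $(|\xi|,\rho)$. Where $\chi_\eps\neq1$, we have $1\leq\eps^{J+2}(|\xi|+\rho)^{4J+8}$. As $\mathcal S(\R^n)$ and $\mathcal R$ are stable under multiplication by polynomials, the estimates follow.
\end{proof}

Expanding $\mathsf j$, using (iii) and integrating by parts in $\xi$, we get the formal identity
\[
[w,w^\sharp](a)=\int\big(\mathscr TF(a)\big)F^\sharp(a)\dd\xi,\qquad\mathscr T=\mathrm{Id}+\sum_{j\geq1}\eps^j\mathscr T_j,
\]
where the $\mathscr T_j$ are differential operators with polynomial coefficients. Let $\{\cdot\}_J$ denote the sum of the terms of degree less than $J$ in a formal series. By \eqref{eq.pairing} and Lemma \ref{lem.quasi},
\begin{equation}\label{eq.ww}
[w^J,w^{\sharp J}](\sigma)=\Big\{\int\big(\mathscr TF(a)\big)F^\sharp(a)\dd\xi\Big\}_J+\mathscr O(\eps^J\|f\|_m).
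\end{equation}

\subsection{The grazing point}
We now compute the same pairing for the true solution. Let
\[
\Gamma(\xi)=\exp\Big(-\frac{\bar\omega}2\big(a^{-1}-Z(a)\big)\xi\cdot\xi\Big).
\]
By \eqref{eq.riccati}, this is a Schwartz function.

\begin{proposition}\label{prop.grazing}
There is a series $\Lambda=\sum\eps^j\Lambda_j$, where each $\Lambda_j$ is a polynomial multiple of $\Gamma$ and $\Lambda_0=\omega^{1/3}(\nu(a)I)^{-1/2}\Gamma$, such that the quasimodes of Lemma \ref{lem.quasi}\,{\rm(ii)} satisfy, uniformly in $\sigma$ and $f$,
\[
[v,w^{\sharp J}](\sigma)=\Big\{\int\Lambda\,F^\sharp(a)\dd\xi\Big\}_J+\mathscr O(\eps^{J-m_0}\|f\|_m).
\]
\end{proposition}

\begin{proof}
Let $L=\ln(1/\eps)$. We consider the times
\[
\tau=a-\frac{\eps^2M}{\lambda(a)},\qquad0\leq M\leq2L.
\]
Let $v_0$ be defined like $v$, with $u$ replaced by the free solution $(2\pi h\tau)^{-d/2}e^{-|z-x|^2/2h\tau}$.

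\smallskip\noindent\emph{Step 1: the incident wave.}
Give $\tau-a$, $q$ and $r$ the weights $2$, $3$ and $4$, and write $\mathscr O_7$ for a Taylor remainder of weight at least $7$. Let $\hat s=s-a$. The derivative of the parallel frame is normal to $\Sigma$, and the Frenet formulas give
\[
\gamma'(a)\cdot(z-\gamma(a))=\hat s+\kappa(a)\hat sr-\tfrac16\kappa(a)^2\hat s^3+\mathscr O_7,\qquad|z-\gamma(a)|^2=\hat s^2+|q'|^2+\mathscr O_7.
\]
Since $x=\gamma(a)-a\gamma'(a)$ and $\hat s=\tau-a+q_1$, we obtain
\[
\frac{|z-x|^2}{2\tau}-S=\frac12\big(a^{-1}-Z(a)\big)q\cdot q+\kappa(a)(\tau-a)r-\frac16\kappa(a)^2(\tau-a)^3+\mathscr O_7.
\]
We have $\kappa=\lambda\nu$ and $\kappa^2=2\lambda^3$. Modulo $\mathscr O_7$, the last two explicit terms therefore add up to $\eps^6(-M\rho+M^3/3)$. On the support of $\chi_\eps$,
\[
\eps^{-6}|\mathscr O_7|\leq C\eps\big(M^{\frac12}+|\xi|^{\frac13}+\rho^{\frac14}\big)^7\leq C\eps^{\frac5{12}}.
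\]
We may thus expand the exponential there. With $\varsigma=\omega^{-1/3}M$ and some polynomials $P_j$,
\begin{equation}\label{eq.v0}
v_0=\nu(a)^{-\frac12}\,\Gamma(\xi)\,e^{\varsigma X-\varsigma^3/3}\Big(1+\sum_{1\leq j<J}\eps^jP_j(M,\xi,\rho)+\mathscr O\big(\eps^J\langle M,\xi,\rho\rangle^m\big)\Big).
\end{equation}
Now $\varsigma X-\varsigma^3/3=\bar\omega(M\rho-M^3/3)-\mu\varsigma$, and
\[
M\rho-\tfrac13M^3-\tfrac23\rho^{\frac32}=-\tfrac13(\sqrt\rho-M)^2(2\sqrt\rho+M)\leq-\tfrac13|\sqrt\rho-M|^3.
\]
It follows that
\begin{equation}\label{eq.envelope}
|e^{\varsigma X-\varsigma^3/3}|\,\mathcal W(\rho)\leq Ce^{(\mu+2)M}e^{-\sqrt\rho}\leq C\eps^{-2\mu-4}e^{-\sqrt\rho}.
\end{equation}
This loss does not depend on $J$. Any power of $M$ costs at most a further factor $C\eps^{-1}$.

\smallskip\noindent\emph{Step 2: conservation of the pairing.}
For $0\leq M\leq2L$, \eqref{eq.gauss} gives $|v|\leq C\eps^{-m_0}|v_0|$ in the tube, and we use \eqref{eq.v0} and \eqref{eq.envelope}. For $\tau\in[a,\sigma]$, we use Corollary \ref{cor.apriori}, noting that $\chi=1$ and $r^2\leq C|h|$ on the support of $\chi_\eps$. In both ranges, \eqref{eq.pairing} and Lemma \ref{lem.quasi} give
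\begin{equation}\label{eq.conserved}
\frac{\mathrm d}{\mathrm d\tau}[v,w^{\sharp J}]=\mathscr O(\eps^{J-m_0}\|f\|_m).
\end{equation}

\smallskip\noindent\emph{Step 3: evaluation for $L\leq M\leq2L$.}
The weight $\mathsf e$ does not depend on $r$. By \eqref{eq.reflected} and \eqref{eq.v0}, on the support of $\chi_\eps$,
\[
|(v-v_0)(\tau,\xi,\rho)|\leq C\eps^{-m_0}|v_0(\tau,\xi,0)|\leq C\eps^{-m_0}e^{-cL^3}=\mathscr O(\eps^\infty).
\]
We may therefore replace $v$ by $v_0$ in the pairing. Insert \eqref{eq.v0}, expand $\mathsf j$ and the $w_j^\sharp$ at $\tau=a$ by Taylor's formula, and remove the cutoff. By \eqref{eq.envelope}, the error is $\mathscr O(\eps^{J-m_0}\|f\|_m)$.

The resulting integrals in $\rho$ are linear combinations of
\begin{equation}\label{eq.laplace}
\int_0^\infty e^{\varsigma X-\varsigma^3/3}\Ai^{(j)}(X)\dd\rho=\omega^{\frac23}(-\varsigma)^j+\mathscr O(\eps^\infty).
\end{equation}
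To check \eqref{eq.laplace}, rotate the contour to $X\in[-\mu,\infty)$ and use the classical formula $\int_\R e^{\varsigma X}\Ai(X)\dd X=e^{\varsigma^3/3}$, valid for $\Re\varsigma>0$. The half-line $X<-\mu$ contributes $\mathscr O(|e^{-\varsigma^3/3}|)=\mathscr O(\eps^\infty)$.

Together with \eqref{eq.conserved}, this shows that
\[
[v,w^{\sharp J}](\sigma)-\sum_{j<J}\eps^jQ_j(M)=\mathscr O(\eps^{J-m_0}\|f\|_m),\qquad L\leq M\leq2L,
\]
where the $Q_j$ are polynomials of degree bounded in terms of $j$. The left-hand side is a polynomial in $M/L$ of bounded degree. By equivalence of norms in finite dimension, the same estimate holds at $M=0$.

By Lemma \ref{lem.quasi}\,(iii) and integration by parts, $Q_j(0)$ is a sum of integrals of the $F_i^\sharp(a)$, $i\leq j$, against fixed polynomial multiples of $\Gamma$. The formal construction commutes with multiplication by $\eps$. Hence $\sum\eps^jQ_j(0)=\int\Lambda F^\sharp(a)\dd\xi$ for a series $\Lambda$ of the stated form. The value of $\Lambda_0$ follows from \eqref{eq.v0} and from \eqref{eq.laplace} with $j=0$.
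\end{proof}

\subsection{Approximation in norm}
The series $\mathscr T$ is formally invertible. We let $w$ be the forward formal solution with $F(a)=\mathscr T^{-1}\Lambda$. In particular, $F_0(a)=\Lambda_0$.

\begin{proposition}\label{prop.main}
For every $J$, we have $\|(\chi v-w^J)(\tau_*)\|\leq C\eps^{J-m_0}$.
\end{proposition}

\begin{proof}
We work on $[a_1,\tau_*]$, where $K=0$, and set $V=\chi v-w^J$. By Corollary \ref{cor.apriori} and Lemma \ref{lem.quasi},
\begin{equation}\label{eq.V}
\|V\|\leq C\eps^{-m_0},\qquad\|(\partial_\tau+\mathscr M)V\|\leq C\eps^J.
\end{equation}
Fix $\sigma\in[a_1,\tau_*]$ and $f\in\mathcal S(\R^n)$. By the choice of $w$, the main terms in \eqref{eq.ww} and in Proposition \ref{prop.grazing} are equal. Thus $|[V,w^{\sharp J}](\sigma)|\leq C\eps^{J-m_0}\|f\|_m$. Moreover, $\|\mathsf j\,w^{\sharp J}(\sigma)-f\otimes\Psi\|\leq C\eps\|f\|_m$. By duality, the function $F_V=\int V\Psi\dd\rho$ satisfies, at every time $\sigma$,
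\[
\|F_V\|_{-m}\leq C\eps^{J-m_0}+C\eps\|V\|.
\]

Let $\vartheta=\eps^{1/(m+1)}$. The spectral theorem gives $\|F_V\|\leq\vartheta\|F_V\|_1+\vartheta^{-m}\|F_V\|_{-m}$. With the notation of Proposition \ref{prop.energy}, we also have $\|F_V\|_1\leq C(\mathcal D^{1/2}+\|V\|)$ and $\|\Pi'V\|\leq\eps\mathcal D^{1/2}$. Since $\vartheta^{-m}\eps=\vartheta$, we deduce that
\[
\|V\|\leq C\vartheta\big(\mathcal D^{\frac12}+\|V\|\big)+C\eps^{J-m_0-1}.
\]
For small $\eps$, this gives $\mathcal N\leq C\vartheta^2\mathcal D+C\eps^{2(J-m_0-1)}$. Inserting this in Proposition \ref{prop.energy} and using \eqref{eq.V}, we get
\[
\mathcal N'\leq-c\,\vartheta^{-2}\big(\mathcal N-C\eps^{2(J-m_0-1)}\big)\qquad\text{on }[a_1,\tau_*].
\]
Therefore $\mathcal N(\tau_*)\leq C\eps^{-2m_0}e^{-c\vartheta^{-2}}+C\eps^{2(J-m_0-1)}$, and the first term is $\mathscr O(\eps^\infty)$.
\end{proof}

\section{Proofs of the main results}\label{sec.proofs}

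\subsection{Proof of Theorem \ref{thm.sector}}

\subsubsection{The heat kernel}
We apply the previous analysis to the reversed path, with the time $\ell-\tau$, the coordinate $-q$ and the matrix $-Z$. The conditions \eqref{eq.riccati} are invariant under this change, and $S$ becomes $\frac\ell2-S$. Returning to the original variables, we can write
\[
\tilde u(\tau,z):=p\Big(\frac{h(\ell-\tau)}2,y,z\Big)=\big(2\pi h(\ell-b)\big)^{-\frac d2}e^{-\frac\ell{2h}-\beta h^{-1/3}}\,\nu^{\frac12}\,\mathsf e^{-1}\,\tilde v.
\]
By Proposition \ref{prop.main}, $\|(\chi\tilde v-\tilde w^J)(\tau_*)\|\leq C\eps^{J-m_0}$, where $\tilde w$ is a backward formal solution whose leading profile satisfies
\[
\tilde F_0(b)=\omega^{\frac13}(\nu(b)I)^{-\frac12}\exp\Big(-\frac{\bar\omega}2\big((\ell-b)^{-1}+Z(b)\big)\xi\cdot\xi\Big).
\]

The semigroup property gives $p(h\ell/2,x,y)=\int_\Omega(u\tilde u)(\tau_*,z)\dd z$. The function
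\[
z\mapsto\frac{\dist(x,z)^2}{2\tau_*}+\frac{\dist(z,y)^2}{2(\ell-\tau_*)}
\]
grows quadratically and reaches its minimum $\frac\ell2$ only at $\gamma(\tau_*)$. By \eqref{eq.gauss}, inserting $\chi^2$ in the integral creates an error $\mathscr O(|e^{-\ell/2h}|e^{-c/|h|})$. Hence
\begin{equation}\label{eq.glue}
p\Big(\frac{h\ell}2,x,y\Big)=\frac{\eps^{3n+4}\,e^{-\frac\ell{2h}-\beta h^{-1/3}}}{(2\pi h)^d\,(a(\ell-b))^{d/2}}\Big([w^J,\tilde w^J](\tau_*)+\mathscr O(\eps^{J-m_0})\Big).
\end{equation}
As $J$ is arbitrary, the last factor has a complete expansion in powers of $\eps$. Its leading term is $\int F_0\tilde F_0\dd\xi$, which does not depend on $\tau\in[a,b]$.

Let $\mathsf Y=\operatorname{diag}(\tau,Y(\tau))$. By \eqref{eq.jacobi} and \eqref{eq.riccati}, the solution of $(\partial_\tau+\mathscr H)F_0=0$ with $F_0(a)=\Lambda_0$ is
\[
F_0=\omega^{\frac13}(\nu(a)I)^{-\frac12}\Big(\frac{a^n}{\det\mathsf Y}\Big)^{\frac12}\exp\Big(-\frac{\bar\omega}2(\mathsf Y'\mathsf Y^{-1}-Z)\xi\cdot\xi\Big).
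\]
We compute the Gaussian integral at $\tau=b$. Since $\mathsf Y(b)+(\ell-b)\mathsf Y'(b)=\mathsf Y(\ell)$,
\[
\int F_0\tilde F_0\dd\xi=\frac{\omega^{2/3}\,\big(2\pi\omega\,a(\ell-b)\big)^{n/2}}{I\sqrt{\nu(a)\nu(b)\,\ell\det Y(\ell)}}.
\]
With \eqref{eq.glue} and \eqref{eq.constants}, this gives the prefactor in \eqref{eq.heat}.

The quotient of $p$ by this prefactor thus has an expansion $1+\sum c_j(\omega)\eps^j$, uniform in $\omega$. The change $(\eps,\xi)\mapsto(-\eps,-\xi)$ leaves $h$, $q$, $r$ and $\eps^2M$ unchanged. It therefore leaves the series $\Lambda$, $\mathscr T$, $w$ and $\tilde w$ invariant, so $c_j=0$ for odd $j$. Finally, the quotient is holomorphic in $h$. By induction, $c_j(\omega)\eps^j$ is a locally uniform limit of rescaled remainders, so it is holomorphic in $h$ as well. Being homogeneous, it is a constant multiple of $h^{j/6}$. This proves \eqref{eq.heat}.

\subsubsection{The Green function}
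We integrate $e^{-t(\mathscr L+k^2)}$ along the ray $t=\sigma\ell/2k$, $\sigma>0$:
\[
G(k,x,y)=\frac\ell{2k}\int_0^\infty e^{-k\ell\sigma/2}\,p\Big(\frac{\sigma\ell}{2k},x,y\Big)\dd\sigma.
\]
By \eqref{eq.gauss}, the region $|\sigma-1|\geq\frac12$ contributes $\mathscr O(|e^{-\ell k}|e^{-c|k|})$. In the remaining region, we insert \eqref{eq.heat} with $h=\sigma/k$. The exponent is
\[
-\ell k-\beta k^{\frac13}-\frac{\ell k(\sigma-1)^2}{2\sigma}-\beta k^{\frac13}\big(\sigma^{-\frac13}-1\big).
\]
Set $\sigma=1+|k|^{-1/2}t$. The third term has real part at most $-ct^2$, and the fourth one is $\mathscr O(|k|^{-1/6}|t|)$. Taylor's formula under the integral gives an expansion in powers of $|k|^{-1/6}$, whose odd terms are odd in $t$ and disappear. The leading term is the prefactor of \eqref{eq.heat} at $h=1/k$, multiplied by $\frac\ell{2k}e^{-\ell k/2}\sqrt{2\pi/\ell k}$. Using holomorphy as above, we obtain \eqref{eq.green}. \qed

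\subsection{Proof of Theorem \ref{thm.wave}}
The function $G$ is the Laplace transform of $E$. By Proposition \ref{prop.shadow}, for all $k_0\geq1$,
\begin{equation}\label{eq.inverse}
E(\ell+T,x,y)=\frac1{2i\pi}\int_{\Re k=k_0}e^{k(\ell+T)}G(k,x,y)\dd k.
\end{equation}
Choose $k_0=(\beta/3T)^{3/2}$, and write $k=k_0\sigma$ and $A=\beta k_0^{1/3}$. Then $k_0T=A/3$.

By Proposition \ref{prop.shadow}, the integrand is bounded by $Ce^{A/3-cA|\sigma|^{1/3}}$. If $\sigma_0$ is a large constant, the part $|\sigma|\geq\sigma_0$ therefore contributes $\mathscr O(e^{-A})$. The remaining segment lies in a fixed sector $|\arg k|\leq\theta_0<\frac\pi2$, where \eqref{eq.green} applies. Its contribution is
\[
\frac{\mathsf C\,k_0^{\frac d2-\frac23}}{2(2\pi)^{d/2}}\,\frac1{2i\pi}\int_{\Re\sigma=1,\ |\sigma|\leq\sigma_0}e^{A(\frac\sigma3-\sigma^{1/3})}\,\sigma^{\frac d2-\frac53}\Big(1+\sum_{1\leq j<J}g_j(k_0\sigma)^{-\frac j3}+\mathscr O(A^{-J})\Big)\dd\sigma.
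\]

The phase has a critical point at $\sigma=1$, with value $-\frac23$ and second derivative $\frac29$. Elsewhere on the line, with $\phi=\arg\sigma\neq0$, we have
\[
(\Re\sigma^{1/3})^3=\frac{\cos^3(\phi/3)}{\cos\phi}>1.
\]
The real part of the phase thus has a unique, non-degenerate maximum at $\sigma=1$. The saddle point method gives an expansion in powers of $A^{-1}$, with leading term
\[
\frac{\mathsf C\,k_0^{\frac d2-\frac23}}{2(2\pi)^{d/2}}\cdot\frac{3}{2\sqrt{\pi A}}\,e^{-\frac23A}.
\]
Since $A=\beta(\beta/3T)^{1/2}$, this is the stated expansion. \qed

\subsection{Proof of Corollary \ref{cor}}
Differentiating \eqref{eq.inverse} with $k_0=1$ and using Proposition \ref{prop.shadow}, we get $|\partial_t^jE|\leq C^{j+1}j!^3$ near $t=\ell$. A Gevrey function of order $\alpha\in(1,3)$ which vanishes for $T<0$ is $\mathscr O(\exp(-cT^{-1/(\alpha-1)}))$, by Taylor's formula. As $1/(\alpha-1)>\frac12$, Theorem \ref{thm.wave} excludes this for $E$.

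The obstacle is non-trapping, so $G(k,x,y)$ extends continuously, with polynomial growth, to $\{\Re k\geq0,\ |k|\geq1\}$; see \cite[Chapter 4]{DZ}. Let $\Phi(k)$ be the quotient of $G$ by the prefactor in \eqref{eq.green}. With \eqref{eq.roughG}, we get $|\Phi|\leq Ce^{C|k|^{1/3}}$ in this region.

Suppose that $\limsup_{N\to+\infty}|\Phi(-iN)|<1$. By conjugation, the same holds for $\Phi(iN)$. The Phragm\'en--Lindel\"of principle shows first that $\Phi$ is bounded, and then that $\limsup_{k\to+\infty}|\Phi(k)|<1$. This contradicts \eqref{eq.green}. Since $\Re(-iN)^{1/3}=\frac{\sqrt3}2N^{1/3}$, the lower bound follows. \qed

\begin{thebibliography}{99}

\bibitem{ABB} S.~B. Alexander, I.~D. Berg, and R.~L. Bishop. The Riemannian obstacle problem. \emph{Illinois J. Math.}, 31, 1987.

\bibitem{BB} V.~M. Babi\v c and V.~S. Buldyrev. \emph{Short-wavelength diffraction theory}. Springer, 1991.

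\bibitem{BLR} C.~Bardos, G.~Lebeau, and J.~Rauch. Scattering frequencies and Gevrey 3 singularities. \emph{Invent. Math.}, 90:77--114, 1987.

\bibitem{B} V.~S. Buslaev. Application of continuous integrals to the derivation of the short-wave asymptotic limit in diffraction problems. \emph{Dokl. Akad. Nauk SSSR}, 160:566--569, 1965.

\bibitem{CGT} J.~Cheeger, M.~Gromov, and M.~Taylor. Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. \emph{J. Differential Geom.}, 17:15--53, 1982.

\bibitem{DZ} S.~Dyatlov and M.~Zworski. \emph{Mathematical theory of scattering resonances}. American Mathematical Society, 2019.

\bibitem{FZ} V.~B. Filippov and A.~B. Zayaev. Rigorous justification of the Friedlander--Keller formulas. \emph{J. Soviet Math.}, 32:134--143, 1986.

\bibitem{F} F.~G. Friedlander. \emph{Sound pulses}. Cambridge University Press, 1958.

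\bibitem{FK} F.~G. Friedlander and J.~B. Keller. Asymptotic expansion of solutions of $(\nabla^2+k^2)u=0$. \emph{Comm. Pure Appl. Math.}, 8:387--394, 1955.

\bibitem{Ha} T.~Harg\'e. Diffraction pour l'\'equation de la chaleur. \emph{Duke Math. J.}, 73, 1994.

\bibitem{HL} T.~Harg\'e and G.~Lebeau. Diffraction par un convexe. \emph{Invent. Math.}, 118:161--196, 1994.

\bibitem{HKR} F.~H\'erau, D.~Krej\v ci\v r\'{\i}k, and N.~Raymond. Semiclassical asymptotics of the Bloch--Torrey operator in two dimensions. arXiv:2402.08574, 2024.

\bibitem{Hs} P.~Hsu. Short-time asymptotics of the heat kernel on a concave boundary. \emph{SIAM J. Math. Anal.}, 20:1109--1127, 1989.

\bibitem{IK} N.~Ikeda and S.~Kusuoka. Short time asymptotics for fundamental solutions of diffusion equations. In \emph{Lecture Notes in Math.}, volume 1322, pages 37--49. Springer, 1988.

\bibitem{K} J.~B. Keller. Geometrical theory of diffraction. \emph{J. Opt. Soc. Amer.}, 52:116--130, 1962.

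\bibitem{La} O.~Lafitte. The kernel of the Neumann operator for a strictly diffractive analytic problem. \emph{Comm. Partial Differential Equations}, 20, 1995.

\bibitem{L} G.~Lebeau. R\'egularit\'e Gevrey 3 pour la diffraction. \emph{Comm. Partial Differential Equations}, 9:1437--1494, 1984.

\bibitem{LK} B.~R. Levy and J.~B. Keller. Diffraction by a smooth object. \emph{Comm. Pure Appl. Math.}, 12:159--209, 1959.

\bibitem{SZ} J.~Sj\"ostrand and M.~Zworski. The complex scaling method for scattering by strictly convex obstacles. \emph{Ark. Mat.}, 33:135--172, 1995.

\bibitem{Z} A.~B. Zayaev. On exact justification of Green's function asymptotics in a shadow for the diffraction problem on a convex contour. \emph{Zap. Nauchn. Sem. LOMI}, 148:79--88, 1985.

\end{thebibliography}

\end{document}
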